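\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\renewcommand{\P}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\F}{\mathbf F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\rank}{\operatorname{rank}}

\title{On the number of sign matrices of given rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a uniformly random $n\times n$ matrix with entries in $\{\pm1\}$, and let $S(n,r)$ be the Stirling number of the second kind. We prove that, uniformly in $2\le k\le n-3$,
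\[\P[\rank(M)\le n-k]=(2+o(1))\,S(n,n-k)\,2^{-k(n-1)}.\]
In other words, rank deficiency of any size is almost always explained entirely by repeated rows or entirely by repeated columns.
\end{abstract}

\maketitle

\section{Introduction}

We determine the asymptotic probability that a random sign matrix has a given corank, however large. Write $S(n,r)$ for the number of partitions of an $n$-element set into $r$ nonempty parts.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ with the following property. Let $2\le k\le n-3$, and let $M$ be uniformly random in $\{\pm1\}^{n\times n}$. Then
\[\P[\rank(M)\le n-k]=\big(2+O(e^{-cn^{1/4}})\big)\,S(n,n-k)\,2^{-k(n-1)}.\]
Moreover, conditioned on $\rank(M)\le n-k$, with probability $1-O(e^{-cn^{1/4}})$ the matrix $M$ has, up to sign, exactly $n-k$ distinct rows or exactly $n-k$ distinct columns.
\end{theorem}

For $k=1$ the same formula, with error $o(1)$, is a recent theorem of Hu, Song and Wu \cite{HSW}, which we do not use. For $k\in\{n-2,n-1\}$ the row and column events coincide, and the factor $2$ becomes $1$. The asymptotics are therefore now known for every $k$. By the usual normalisation of the first row and column, Theorem~\ref{thm:main} also shows that there are $(2+o(1))S(n+1,r+1)2^{rn}$ matrices of rank $r$ in $\{0,1\}^{n\times n}$, uniformly in $2\le r\le n-2$.

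We do not determine the true order of the error term. It cannot be improved beyond $e^{-O(\sqrt n)}$: for $r=n-k=\lfloor\sqrt n\rfloor$, take the matrices which have $r-1$ distinct rows up to sign once the first column is deleted. Almost all of them fail the second conclusion, and their share is of order $2^{-r}S(n,r-1)/S(n,r)=e^{-\Theta(\sqrt n)}$.

\subsection{History}
Koml\'os \cite{Kom} showed that $M$ is singular with probability $o(1)$, and Kahn, Koml\'os and Szemer\'edi \cite{KKS} gave the first exponential bound. After improvements in \cite{TV06,TV07,BVW}, Tikhomirov \cite{Tik} obtained $(1/2+o(1))^n$, and Hu, Song and Wu \cite{HSW} obtained $(2+o(1))n^22^{-n}$.

For general $k$, Rudelson \cite{Rud} proved $\P[\rank(M)\le n-k]\le e^{-cnk}$ when $k\le c\sqrt n$. Hunter, Kwan, Sauermann and Sawhney \cite{HKSS} proved this for all $k$, and Polavarapu \cite{Pol} extended their theorem to general independent entries. The conjecture recorded in \cite{HKSS} is that the probability is $(1/2+o(1))^{nk}$. This was established for fixed $k$ by Jain, Sah and Sawhney \cite{JSS}, and for $k=o(\sqrt{\log n})$ by Song and Wang \cite{SW}. As $S(n,n-k)\le n^{2k}$, Theorem~\ref{thm:main} contains the conjecture, and it replaces the undetermined factor $2^{o(nk)}$ by an exact expression.

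At the opposite extreme, Kupavskii and Weltge \cite{KW} and Kupavskii and Tsarev \cite{KT} bounded the number of distinct rows times the number of distinct columns of a $\{0,1\}$-matrix of given rank. We use both results.

\subsection{Proof ideas}
Put $r=n-k$. As in \cite{Odl,KKS,HKSS}, we fix $r$ rows forming a basis and ask how many sign vectors lie in their span. If there are $2rX$ of them, we must essentially bound the $k$-th moment of $X$ on the event $X>1$.

When $k\le\eps n$, fairly crude tail bounds for $X$ suffice. Their source is Lemma~\ref{lem:kernel}, a version of Tikhomirov's inversion of randomness \cite{Tik} for kernels of dimension up to $\eps n$. We reduce the kernel vectors modulo powers of $3$ and raise the moduli until equidistribution is about to fail in every direction. A moment computation shows that this is very rare. Modular counting of structured vectors appears in \cite{FJLS}, and moments of Fourier sums are used for a single kernel vector in \cite{HSW}.

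When $k>\eps n$, we remove columns one at a time until the previous case applies, somewhat as in the Kleitman--Winston method \cite{KlW}. Each step must lose almost nothing, which calls for a robust form of the Kupavskii--Weltge inequality (Proposition~\ref{prop:degree}). We obtain it by viewing the matrix, modulo $2$, as part of a Hadamard matrix. The total loss is $n^{O(r)}$, which is affordable unless $X\le n^{O(1)}$. In that last case the extra sign vectors can be traced to polylogarithmically many rows.

\subsection{Notation and standard facts}
Let $\Omega_n=\{\pm1\}^n$. A \emph{random} matrix has independent uniform sign entries. Ranks are over $\Q$ unless stated otherwise, logarithms are in base $2$, and $n$ is always large. The \emph{weight} of a vector is its number of nonzero entries. We use Odlyzko's bound \cite{Odl} freely: over $\Q$ or $\F_3$, an affine subspace of dimension $d$ projects injectively onto $d$ coordinates, so it has at most $2^d$ points in $\Omega_n$ and at most $3^d$ in $\{0,\pm1\}^n$. We also need the following inequality of Hal\'asz type \cite{Hal,FJZ}.

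\begin{lemma}\label{lem:halasz}
Let $F$ be a $d\times m$ matrix over $\Q$ or $\Z/q\Z$, with $q$ odd, having $D$ disjoint invertible $d\times d$ submatrices. For uniform $x\in\Omega_m$ and any $z$ we have $\P[Fx=z]\le h^d$, where $h$ is the mean of $|\cos2\pi u|^D$ over $u\in\R/\Z$ or $u\in q^{-1}\Z/\Z$ respectively. As $D\to\infty$, $h$ tends to $0$ or $1/q$ respectively.
\end{lemma}
\begin{proof}
Over $\Q$, clear denominators. Fourier inversion bounds the probability by $\E_\theta\prod_i|\cos(2\pi\theta\cdot F_i)|$, where $F_i$ are the columns. Keep only the $D$ blocks and apply H\"older's inequality. Within a block, the $\theta\cdot F_i$ are independent and uniform.
\end{proof}

\section{Reduction to estimates for sign vectors in a row space}

For a sign matrix $R$, let $A(R)$ be the set of sign vectors in its row space. If $R$ has $r$ rows, $j$ columns and rank $r$, put
\[X(R)=\frac{|A(R)|}{2r},\qquad \cA(R)=\{a\in\Z_{(2)}^r:aR\in\Omega_j\},\qquad Y(R)=\frac{|\cA(R)|}{2r},\]
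where $\Z_{(2)}$ is the ring of rationals with odd denominator. Then $1\le Y(R)\le X(R)\le2^r$. If the rows are dependent, put $X(R)=Y(R)=0$. For $b\in\Omega_r$, let $\deg(b)$ be the proportion of $a\in\cA(R)$ with $a\cdot b=\pm1$. Appending the column $b$ to $R$ multiplies $Y(R)$ by $\deg(b)$.

The proof rests on three propositions, proved in the later sections.

\begin{proposition}\label{prop:tails}
Let $c_1=10^{-4}$ and $\delta=c_1/4$. There is $\eps\in(0,c_1/10)$ such that the following hold for $2\le k\le\eps n$, a random $(n-k)\times n$ matrix $R$ and a random $n\times n$ matrix $M$.
\begin{enumerate}[(a)]
\item $\P[X(R)>2^{s-1}]\le2^{-c_1n\min(s,k)}$ for every integer $s\ge1$.
\item $\P[X(R)>2^{\delta n}]\le2^{-0.87kn}$.
\item $\P[\rank(M)=n-k\text{ and }|A(M)|,|A(M^T)|\ge2^{\delta n}]\le2^{-1.5kn}$.
\end{enumerate}
\end{proposition}

If $s\le\delta n+1$ and $k\le\eps n$, then $sk\le c_1n\min(s,k)/2$. So (a) gives, for integers $s_0\ge1$,
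\begin{equation}\label{eq:moment}
\E[X(R)^k;\ 2^{s_0-1}<X(R)\le2^{\delta n}]\le n2^{-c_1n\min(s_0,k)/2}.
\end{equation}

\begin{proposition}\label{prop:degree}
Fix $\alpha\in(0,1)$ and $K\ge1$. There is $C$ such that the following hold for large $r$, every sign matrix $R$ with $r$ rows and rank $r$, every $p\ge\alpha r$, and uniform $b\in\Omega_r$.
\begin{enumerate}[(a)]
\item $\E[\deg(b)^p]\le2^{r/100}/Y(R)$.
\item If $R_0$ consists of at most $2r$ columns of $R$ and has rank $r$, then
\[\E[\deg(b)^p;\ b^T(R_0R_0^T)^{-1}b\le K]\le(1+Cr/p)/Y(R).\]
\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop:poly}
Fix $\eps,C>0$. Let $r\le(1-\eps)n$ and $1<x\le n^C$. A random $r\times n$ matrix $R$ satisfies
\[\P[X(R)\ge x]\le x^{-n}\exp((\log n)^{O(1)}).\]
\end{proposition}

We also quote the following.

\begin{theorem}[{\cite{KW}, \cite[Theorem 3]{KT}}]\label{thm:KW}
Suppose that $\cA,B\subseteq\R^d$ both span $\R^d$, and that $a\cdot b\in\{0,1\}$ for all $a\in\cA$, $b\in B$. Then $|\cA||B|\le(d+1)2^d$. If $|\cA|,|B|\ge d+2$, then $|\cA||B|\le d2^d+2d$.
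\end{theorem}

Now let $\cA,B\subseteq\Q^m$ be symmetric spanning sets with all products $a\cdot b$ in $\{\pm1\}$. Choose representatives up to sign so that the matrix of products has first row and column all ones. Subtracting it from the all-ones matrix and halving gives a $\{0,1\}$-matrix of rank $m-1$ with distinct rows and distinct columns. Hence
\begin{equation}\label{eq:KW}
|\cA||B|\le m2^{m+1},\qquad\text{and}\qquad|\cA||B|\le\Big(1-\frac1{4m}\Big)m2^{m+1}\quad\text{if }|\cA|,|B|>2m.
\end{equation}
(In the second case the first bound forces $m\ge4$, so $2(m-1)\le\frac34 2^{m-1}$.)

Call $B\subseteq\Omega_m$ \emph{closed} if $B=\{b\in\Omega_m:a\cdot b=\pm1\text{ for all }a\in\cF\}$ for some $\cF\subseteq\Q^m$. The condition $a\cdot b=\pm1$ says that $bb^T$ is orthogonal to $aa^T-I/m$. So a closed set is determined by the span of its matrices $bb^T$, and hence by $m^2$ of its elements. Thus $\Omega_m$ has at most $2^{m^3}$ nonempty closed subsets.

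\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $r=n-k$ and $N=N(n,r)=S(n,r)2^{k+rn}$, and note that $r^k\le S(n,r)\le\binom nr r^k$. Call an $n\times n$ sign matrix of rank $r$ \emph{exceptional} if, up to sign, it has more than $r$ distinct rows and more than $r$ distinct columns. Take $\eps$ from Proposition~\ref{prop:tails}.

\begin{claim}\label{clm:smallk}
If $2\le k\le\eps n$, there are at most $e^{-\Omega(n)}N$ exceptional matrices.
\end{claim}
\begin{claim}\label{clm:smallr}
If $r\le n^{1/4}/2$, there are at most $e^{-n/(8r)}N$ exceptional matrices.
\end{claim}
\begin{claim}\label{clm:middle}
If $k>\eps n$ and $r>n^{1/4}/2$, there are at most $e^{-\Omega(r)}N$ exceptional matrices.
\end{claim}

By \cite{KKS}, a random $r\times n$ matrix has rank $r$ with probability $1-e^{-\Omega(n)}$. So there are $(1-e^{-\Omega(n)})N$ matrices of rank $r$ with exactly $r$ rows up to sign, and equally many with exactly $r$ columns up to sign. The number with both properties is at most
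\[(2^kS(n,r))^22^{r^2}\le\binom nk(2r2^{-r})^kN.\]
For $r\ge3$ this is $e^{-\Omega(n)}N$: use $2r2^{-r}\le3/4$ when $r\le\eps n$, and $\binom nk\le n^k$ otherwise. Finally, $S(n,r-1)\le\binom r2S(n,r)$ gives $N(n,r-1)\le n^22^{-n}N(n,r)$, so by the claims all smaller ranks together contribute $e^{-\Omega(n)}N$. The theorem follows on dividing by $2^{n^2}$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:smallk}]
By Proposition~\ref{prop:tails}(c) and transposition, it suffices to count exceptional $M$ with $|A(M)|<2^{\delta n}$. Choose $r$ rows forming a basis $R$. Then $X(R)>1$, and the other rows lie in $A(R)$. By \eqref{eq:moment}, the count is at most $\binom nk(2r)^k2^{rn}\cdot n2^{-c_1n/2}$. Counting partitions into $k$ pairs and singletons gives $S(n,r)\ge\binom nk(r/4)^k$. So the count is at most $4^kn2^{-c_1n/2}N=e^{-\Omega(n)}N$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:smallr}]
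Choose $r$ basis rows $R$ of an exceptional matrix, and write every row as $aR$. These vectors $a$ define a closed set $B\subseteq\Omega_r$ containing the columns of $R$, and they lie in $\cA=\{a\in\Q^r:a\cdot b=\pm1\text{ for all }b\in B\}$. Both $\cA$ and $B$ span and have more than $2r$ elements. Given $B$ and the positions of the basis rows, there are at most $|\cA|^n|B|^n$ matrices. By \eqref{eq:KW}, the total is at most
\[2^{r^3}n^re^{-n/(4r)}(2r2^r)^n\le2^{r^3}(2rn)^re^{-n/(4r)}N\le e^{-n/(8r)}N.\qedhere\]
\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:middle}]
As $\Z_{(2)}$ is a discrete valuation ring, some $r$ rows of a rank $r$ matrix $M$ generate all its rows over $\Z_{(2)}$. Call such a submatrix $R$ a \emph{$2$-adic basis}. The other rows are $a_1R,\dots,a_kR$ with $a_i\in\cA(R)$. Put $X(M)=X(R)$ and $Y(M)=Y(R)$; these do not depend on the choice of $R$. Let
\[y_0=2^{0.6r},\qquad p_0=\lfloor\eps^2r\rfloor,\qquad n_0=r+p_0.\]
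We apply Proposition~\ref{prop:degree} with $\alpha=\eps^2/3$ and $K=\eps^{-2}$. Let $C_1$ be a large constant. Up to transposition, each exceptional matrix falls into one of the three cases below. In expectations, $R$ is a random $r\times n$ matrix.

\smallskip\emph{Case 1: $Y(M),Y(M^T)>y_0$.}
Let $q=\lfloor k/2\rfloor$. Given $R$ and $a_1,\dots,a_k$, let $Z$ count the $b\in\Omega_r$ with $a_i\cdot b=\pm1$ for all $i$. Then $Z=|A(M^T)|>y_0$. Let $R^+$ be $R$ with $q$ random columns appended. For fixed $R$, double counting and $q$ applications of Proposition~\ref{prop:degree}(a) give
\[\sum_{a_1,\dots,a_k\in\cA(R)}Z^q=2^{rq}(2r)^k\,\E[Y(R^+)^k\mid R]\le2^{1.01rq}(2r)^kY(R)^{k-q}.\]
Since $Z>y_0$ and $Y(R)>y_0$, this case has at most $\binom nr2^{1.01rq}y_0^{-2q}\,\E[Y(R)^k]\,N$ matrices. To bound the expectation, move $r$ independent columns to the front, and remove the last $k-p_0$ columns using Proposition~\ref{prop:degree}(a). This gives $\E[Y(R)^k]\le\binom nr2^{rk/100}2^{rp_0}$. As $p_0\le k/100$, the count is at most $4^n2^{-0.19rq+0.02rk}N\le2^{-0.05rk}N$.

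\smallskip\emph{Case 2: $Y(M)\le y_0$ and $X(M)\ge n^{C_1}$.}
Given a $2$-adic basis $R$, let $R_0$ consist of $n_0$ of its columns, chosen to maximise $\det(R_0R_0^T)$. Then $R_0$ has rank $r$ and $X(R_0)\ge X(R)$. Let $b$ be any other column, and put $\Sigma=R_0R_0^T+bb^T$. The $n_0+1$ numbers $v^T\Sigma^{-1}v$, for $v$ a column of $(R_0\,|\,b)$, sum to $r$. Since $\det(\Sigma-vv^T)=(1-v^T\Sigma^{-1}v)\det\Sigma$, the smallest is attained at $b$. Therefore $b^T\Sigma^{-1}b\le r/(n_0+1)$, which rearranges to
\begin{equation}\label{eq:leverage}
b^T(R_0R_0^T)^{-1}b\le r/(p_0+1)\le K.
\end{equation}
At the cost of a factor $\binom n{n_0}\le n^{2r}$, we may take $R_0$ to be the first $n_0$ columns.

For $p_0\le p\le k$, let $Y_p$ be the value of $Y$ on the first $r+p$ columns of $R$. Let $\mathcal E_p$ be the event that $X(R_0)\ge n^{C_1}$ and columns $n_0+1,\dots,r+p$ satisfy \eqref{eq:leverage}. Put $q=\lfloor p_0/2\rfloor$ and $\Phi_p(y)=y^{p-q}\min(y,y_0)^q$. Then this case has at most $n^{3r}\,\E[\Phi_k(Y_k);\mathcal E_k]\,N$ matrices. For $0\le u\le1$ we have $\Phi_p(uy)\le u^{p-q}y\,\Phi_{p-1}(y)$. Hence, for $p>p_0$, Proposition~\ref{prop:degree}(b) gives
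\[\E[\Phi_p(Y_p);\mathcal E_p]\le\Big(1+\frac{Cr}{p-q}\Big)\E[\Phi_{p-1}(Y_{p-1});\mathcal E_{p-1}].\]
The product of these factors is $n^{O(r)}$, with implied constant independent of $C_1$.

Finally we apply Proposition~\ref{prop:tails} to the $r\times n_0$ matrix $R_0$. Use \eqref{eq:moment} with $s_0=\lfloor C_1\log n\rfloor\le p_0$ when $X(R_0)\le2^{\delta n_0}$, and otherwise use part (b) and $\Phi_{p_0}(2^r)\le2^{0.81rp_0}$. As $Y_{p_0}\le X(R_0)$, we obtain
\[\E[\Phi_{p_0}(Y_{p_0});\mathcal E_{p_0}]\le n2^{-c_1rs_0/2}+2^{-0.06rp_0}\le n^{-c_1C_1r/3}.\]
For large $C_1$, this case has at most $n^{-r}N$ matrices.

\smallskip\emph{Case 3: $X(M)<n^{C_1}$.}
This time choose a basis $R$ of the row space greedily from the top, and let $R_j$ be its first $j$ rows. The rows of $M$ after the $j$-th basis row and before the next lie in $A(R_j)$. So the number of $M$ giving rise to $R$ is at most
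\[\sum_{m_1+\dots+m_r=k}\ \prod_{j=1}^r|A(R_j)|^{m_j}\le2^kS(n,r)\max_jX(R_j)^k,\]
by the identity $\sum\prod_jj^{m_j}=S(n,r)$. For exceptional $M$ in this case, the maximum of the $X(R_j)$ lies in $(1,n^{C_1+1}]$. Each $X(R_j)$ has $n^{O(1)}$ possible values there. So it suffices to prove $x^k\P[X(R_j)\ge x]\le e^{-\Omega(r)}$ for $j\le r$ and $1<x\le n^{C_1+1}$.

For $x\ge2^{c_1/2}$ this follows from Proposition~\ref{prop:poly}, since $x^{k-n}=x^{-r}$. For smaller $x$, extend $R_j$ by random rows to an $(n-2)\times n$ matrix. If $X(R_j)>1$, then with probability at least $1/2$ the extension has full rank, in which case it too has $X>1$. So Proposition~\ref{prop:tails}(a) gives $\P[X(R_j)>1]\le2^{1-c_1n}$, which is enough.
\end{proof}

\section{Proof of Proposition~\ref{prop:tails}}

The main input is the following lemma, proved in the next section.

\begin{lemma}\label{lem:kernel}
For $\delta,\eta\in(0,1)$ and an integer $L\ge1$ there is $\eps>0$ such that the following holds for $1\le d\le\eps n$ and $m\ge n-Ld$. Let $R$ be a random $m\times n$ matrix. With probability at least $1-2^{-Ldn}$, there is no integer $d\times n$ matrix $W$ such that
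\begin{enumerate}[(i)]
\item $RW^T=0$;
\item every nontrivial $\F_3$-combination of the rows of $W$ modulo $3$ has weight greater than $\eta n$;
\item $Wx=0$ for at least $2^{\delta n}$ points $x\in\Omega_n$.
\end{enumerate}
\end{lemma}

Fix $\eta>0$ so that $\F_3^n$ has at most $2^{n/100}$ vectors of weight at most $\eta n$. Call a vector in $\F_3^m$, where $m\le n$, \emph{short} if its weight is at most $\eta n$.

\begin{lemma}\label{lem:short}
Let $R$ be a random $m\times n$ matrix with $m\le n$, and let $\cF$ be the set of short $f\in\F_3^m$ for which $fR$ has no zero entry modulo $3$. Then $\cF$ contains a vector of weight at least $2$ with probability at most $2^{-0.4n}$. For every integer $t\ge1$, we have $\P[|\cF|>(2m+1)3^{432t}]\le2^{-2tn}$.
\end{lemma}
\begin{proof}
If $f$ has weight $w\ge2$ and $x\in\Omega_m$ is uniform, then $\P[f\cdot x=0]=\frac13+\frac23(-\frac12)^w\ge\frac14$. A union bound gives the first assertion.

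Greedily build a list $f_1,\dots,f_a\in\cF$ whose matrix has three disjoint invertible $a\times a$ submatrices, on column sets $T_1,T_2,T_3$. Lemma~\ref{lem:halasz} with $h=5/12$ shows that a fixed such list lies in $\cF$ with probability at most $(5/6)^{an}$. So we reach $a=8t$ with probability at most $2^{-2.02tn}$.

Suppose that we get stuck earlier. Let $T=T_1\cup T_2\cup T_3$ and $U=\operatorname{span}(f_1,\dots,f_a)+\F_3^T$, so $\dim U\le32t$. Every $f\in\cF$ is congruent modulo $U$ to a vector of weight at most $2$. Indeed, otherwise for each $l$ we subtract from $f$ the combination of the $f_i$ agreeing with it on $T_l$. The result has at least three nonzero entries outside $T$. We can then enlarge $T_1,T_2,T_3$ by distinct coordinates and add $f$ to the list.

Next take a maximal list $g_1,\dots,g_b\in\cF$ congruent modulo $U$ to vectors $h_i$ of weight $2$ with disjoint supports. For any constants $z_i$, the events $h_i\cdot x\ne z_i$ are independent and have probability at most $3/4$. Summing over the possible restrictions of $u\mapsto u\cdot x$ to $U$, we see that $\P[g_i\cdot x\ne0\text{ for all }i]\le3^{32t}(3/4)^b$. Taking a union bound over the two lists, the probability that $b\ge200t$ is at most
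\[8t\cdot2^{2.08tn}\big(3^{32t}(3/4)^{200t}\big)^n\le2^{-29tn}.\]
If $b<200t$, enlarge $U$ by the coordinate vectors in the supports of the $h_i$. Then $\dim U\le432t$, and every $f\in\cF$ is congruent modulo $U$ to a vector of weight at most $1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tails}]
Let $r=n-k$, and take $\eps$ small. The integer vectors in a rational kernel form a saturated lattice, so their reductions modulo $3$ form a space of the same dimension, which we call the \emph{reduced kernel}. If a complement to the span of its short vectors has dimension at least $d$, then lifting $d$ independent vectors of this complement gives a matrix $W$ satisfying (i) and (ii) of Lemma~\ref{lem:kernel}.

\smallskip\emph{Parts (b) and (c).}
Apply Lemma~\ref{lem:kernel} with $d=\lceil k/10\rceil$ and $L=30$. Outside an event of probability $2^{-3kn}$, if $R$ has rank $r$ and $|A(R)|\ge2^{\delta n}$, then $R$ annihilates $d'=\lceil0.9k\rceil$ independent short vectors modulo $3$. The latter has probability at most $2^{(n/100-r)d'}\le2^{-0.88kn}$, which proves (b).

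The same reasoning applies to $M$ and $M^T$. A matrix with $d'$ prescribed independent kernel vectors on each side is determined by an $(n-d')\times(n-d')$ submatrix. So the probability in (c) is at most $2\cdot2^{-3kn}+2^{nd'/50}2^{-2nd'+d'^2}\le2^{-1.5kn}$.

\smallskip\emph{Part (a).}
It suffices to show that
\begin{equation}\label{eq:tails}
\P[X(R)>1]\le2^{-n/3},\qquad\P[X(R)>2^{700t}]\le2^{-tn/3}\quad\text{for integers }1\le t\le k/2.
\end{equation}
Indeed, for $t=\min(\lfloor(s-1)/700\rfloor,\lfloor k/2\rfloor)$ these give $\P[X(R)>2^{s-1}]\le2^{-(t+1)n/6}$, and $t+1\ge\min(s,k)/700$.

Fix $1\le t\le k/2$ and suppose that $R$ has rank $r$. Repeatedly append to $R$ a point of $A(R)$ which, modulo $3$, is not a short combination of the rows already present. Stop when this is impossible or $t$ rows have been added, and call the result $R^+$.

Suppose that $t$ rows are added. The reduced left kernel of $R^+$ has dimension $t$, and by construction its short vectors are supported on the rows of $R$. Put $d=\lceil t/2\rceil$. The probability that $R$ has $d$ independent short left kernel vectors modulo $3$ is at most $2^{-0.99dn}$. Otherwise $(R^+)^T$ admits a matrix $W$ with $d$ rows satisfying (i) and (ii).

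We bound the probability that a \emph{random} $(r+t)\times n$ matrix has rank $r$ and admits such a $W$. If its column space contains at least $2^{n/100}$ sign vectors, Lemma~\ref{lem:kernel} in dimension $r+t$, with $L=5$, gives the bound $2^{-2.4tn}$. If not, then choosing $r$ basis columns gives the bound $\binom nk2^{(n/100-r)k}\le2^{-1.8tn}$. Passing from $R^+$ back to $R$ costs a factor $2^{tn}$. Altogether, $t$ rows are added with probability at most $2^{-0.4tn}$.

If only $u<t$ rows are added, then $|A(R)|\le|\cF|$, where $\cF$ is the set in Lemma~\ref{lem:short} for $R^+$. For $t=1$ we have $R^+=R$, and $X(R)>1$ forces a vector of weight at least $2$ in $\cF$. This gives the first bound in \eqref{eq:tails}. For the second, $X(R)>2^{700t}$ forces $|\cF|>(2(r+u)+1)3^{432t}$, and this happens with probability at most $\sum_{u<t}2^{un}2^{-2tn}\le2^{-tn}$.
\end{proof}

\section{Proof of Lemma~\ref{lem:kernel}}

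Deleting rows, we may assume that $m=n-Ld$. We choose a large power $q_0$ of $3$, then a large even $D$, and then a small $\eps$.

Suppose that $W$ satisfies (i)--(iii). For a tuple $q=(q_1,\dots,q_d)$ of powers of $3$, all at least $q_0$, write $|q|=q_1\cdots q_d$ and
\[g(q)=|q|\cdot\P_{x\in\Omega_n}[(Wx)_j\equiv0\bmod q_j\text{ for all }j].\]
Call $q$ \emph{admissible} if $g(q)\le2+n^{-1}\log_3|q|$. By (ii), every combination of the rows of $W$ with coefficients not all divisible by $q_0$ has more than $\eta n$ nonzero entries modulo $q_0$. So Fourier inversion gives
\[g(q_0,\dots,q_0)\le1+q_0^d\cos(\pi/q_0)^{\eta n}\le2,\]
and this tuple is admissible. By (iii) we have $g(q)\ge|q|2^{(\delta-1)n}$. Consequently every admissible $q$ satisfies
\begin{equation}\label{eq:admissible}
\log_3|q|\le n,\qquad g(q)\le3,\qquad|q|\le3\cdot2^{(1-\delta)n}.
\end{equation}
Take an admissible $q$ with $|q|$ maximal, and let $q^{(j)}$ be obtained by tripling $q_j$. Then
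\begin{equation}\label{eq:jump}
\Delta_j:=g(q^{(j)})-g(q)\ge1/n\qquad\text{for all }j.
\end{equation}

There are at most $n^d$ possibilities for $q$; fix one. Let $H=\prod_j\Z/3q_j\Z$, so $|H|\le2^{(1-\delta/2)n}$. The numbers $g(q)$ and $\Delta_j$ depend only on the image $w\in H^n$ of the columns of $W$. For a fixed $w$ with $g(q)\le3$, all rows of $R$ satisfy the $d$ congruences with probability at most $(3/|q|)^m$. By \eqref{eq:jump} and Markov's inequality, the contribution of $q$ is at most
\begin{equation}\label{eq:union}
|H|^n(3/|q|)^mn^{Dd}\,\E_w\prod_j\Delta_j^D\le2^{(L+5)dn}\,\E_w\prod_j\Delta_j^D,
\end{equation}
where $w$ is now uniform in $H^n$.

Let $\Xi_j$ be the set of $\xi\in H$ with $3\nmid\xi_j$ and $3\mid\xi_i$ for all $i\ne j$. Then
\[\Delta_j=\sum_{\xi\in\Xi_j}\E_x\exp\Big(2\pi\mathrm i\sum_i\frac{\xi_i(Wx)_i}{3q_i}\Big).\]
Expanding the product and averaging over $w$, we get $\E_w\prod_j\Delta_j^D=\E Z$ for the following random variable $Z$. Take a random $Dd\times n$ matrix $\Gamma$ with rows indexed by $(j,l)\in[d]\times[D]$. Then $Z$ is the number of tuples $(\xi^{jl})$, with $\xi^{jl}\in\Xi_j$, such that
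\[\sum_{j,l}\Gamma_{(j,l),t}\,\xi^{jl}=0\text{ in }H\qquad\text{for every }t\in[n].\]

If $\Gamma$ has rank $Dd-\kappa$ modulo $3$, it has a minor of this size which is invertible modulo every power of $3$. Hence $Z\le|H|^\kappa$. By Odlyzko's bound, $\P[\kappa\ge i]\le\binom{Dd}i2^{(Dd-n)i}\le2^{-(1-\delta/8)ni}$. With $a=\delta/4$, it follows that
\[\E Z^{1+a}\le\sum_{i\ge0}2^{(1-\delta/4)ni}2^{-(1-\delta/8)ni}\le2.\]

If $Z>0$, reduce a solution modulo $q_0$. This gives a $d\times Dd$ matrix over $\Z/q_0\Z$ annihilating every column of $\Gamma$. For each $l$, its columns $\xi^{1l},\dots,\xi^{dl}$ form a matrix which is diagonal and invertible modulo $3$. So Lemma~\ref{lem:halasz} applies with $h\le2/q_0$, and
\[\P[Z>0]\le q_0^{Dd^2}(2/q_0)^{dn}\le(3/q_0)^{dn}.\]
H\"older's inequality now gives $\E Z\le2(3/q_0)^{dna/(1+a)}$. If $q_0$ is large in terms of $\delta$ and $L$, then the sum of \eqref{eq:union} over $q$ is at most $2^{-Ldn}$.\qed

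\section{Proof of Proposition~\ref{prop:degree}}

Write $\cA=\cA(R)$ and $Y=Y(R)$. We first show that few $b$ have degree bounded away from zero.

\begin{lemma}\label{lem:coarse}
Fix $\gamma,\beta\in(0,1)$. For large $r$, we have $\P[\deg(b)\ge\gamma]\le2^{\beta r}/|\cA|$.
\end{lemma}

For this we need to know that sums of sign vectors are well spread modulo a power of $2$.

\begin{lemma}\label{lem:sums}
Let $Q=2^\lambda\ge4$, and let $m$ be large in terms of $Q$. If $x_1,\dots,x_m$ are independent and uniform in a set $T\subseteq\Omega_r$, then $\P[\sum_ix_i\equiv z\bmod Q]\le3^r|T|^{-\lambda}$ for every $z$.
\end{lemma}
\begin{proof}
Define $P>1$ by $1/P=1-\lambda/m$. It suffices to show that nonnegative functions $f_i$ on $\Omega_r$ satisfy
\[\sum_{x_1+\dots+x_m\equiv z}\ \prod_if_i(x_i)\le3^r\prod_i\|f_i\|_{\ell^P},\]
since we may take $f_i=1_T/|T|$. The case $r=1$ implies the general case by induction: fix the last coordinates, and then apply the case $r=1$ to the functions $t\mapsto\|f_i(\cdot,t)\|_{\ell^P}$.

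For $r=1$, scale each $f_i$ to a probability distribution, with smaller value $\mu_i$. Let $\mu$ be the mean of the $\mu_i$, and let $h_2$ be the binary entropy function. R\'enyi entropy of order $P$ is at most Shannon entropy, and $h_2$ is concave, so $\prod_i\|f_i\|_{\ell^P}\ge2^{-\lambda h_2(\mu)}$. If $\mu<Q^3/m$, this is at least $1/2$ and we are done. Otherwise it is at least $1/Q$. At each frequency other than $0$ and $Q/2$, the Fourier coefficient of $f_i$ has modulus at most $e^{-16\mu_i/Q^2}$. So the left side is at most $2/Q+e^{-16Q}\le3/Q$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:coarse}]
Suppose that $B=\{b:\deg(b)\ge\gamma\}$ is nonempty, and take $a\in\cA$ and $b\in B$ independent and uniform. Both sets are symmetric, so $\P[a\cdot b=1]\ge\gamma/2$. Let $q$ be a large constant power of $2$, and note that elements of $\Z_{(2)}$ can be reduced modulo $q$. By Fourier inversion, at least $\gamma q/4$ characters $\psi$ of $\Z/q\Z$ have $|\E\psi(a\cdot b)|\ge\gamma/4$. One of these has order $Q=2^\lambda\ge\gamma q/4$.

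Let $m$ be a large even constant, and let $a^*,b^*$ be sums of $m$ independent copies of $a,b$. Two applications of Jensen's inequality give $\E\psi(a^*\cdot b^*)\ge(\gamma/4)^{m^2}$. Lemma~\ref{lem:sums} bounds the atoms of $b^*$ modulo $Q$ by $3^r|B|^{-\lambda}$. It bounds those of $a^*$ by $3^r|\cA|^{-\lambda}$, since an invertible $r\times r$ submatrix of $R$ maps $\cA$ injectively into $\Omega_r$. The matrix $(\psi(u\cdot v))$, indexed by $u,v\in(\Z/Q\Z)^r$, has operator norm $Q^{r/2}$. Therefore
\[(\gamma/4)^{2m^2}\le Q^r9^r(|\cA||B|)^{-\lambda}.\]
If $q$, and hence $\lambda$, is large enough, this gives $|\cA||B|\le2^{(1+\beta)r}$ for large $r$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:degree}]
Let $\gamma=2^{-2/\alpha}$, so that $\gamma^p\le2^{-r}2^{-p/\alpha}$. Part (a) follows from $\E[\deg(b)^p]\le\P[\deg(b)\ge\gamma]+\gamma^p$ and Lemma~\ref{lem:coarse}.

For (b), note that $a\cdot b$ is odd for all $a\in\cA$ and $b\in\Omega_r$, because this holds when $b$ is a column of $R$. Define $\chi(a,b)\in\{\pm1\}$ by $\chi(a,b)\equiv a\cdot b\bmod4$. Up to a sign depending only on $a$, the function $\chi(a,\cdot)$ is the character $b\mapsto\prod_{i:\,a_i\text{ odd}}b_i$. If $a$ and $a'$ give the same character, then evaluating on the columns of $R$ shows $aR=\pm a'R$, so $a=\pm a'$. Hence, for any odd map $U$ from $\cA$ to a Hilbert space, Parseval's identity gives
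\begin{equation}\label{eq:parseval}
\E_b\|\E_a\chi(a,b)U(a)\|^2=\frac{\E_a\|U(a)\|^2}{rY}.
\end{equation}

Let $B_\theta$ be the set of $b$ with $b^T(R_0R_0^T)^{-1}b\le K$ and $\deg(b)\ge1-\theta$, and put $\nu(\theta)=Y\,\P[b\in B_\theta]$. Every $a\in\cA$ has $\|aR_0\|^2\le2r$. So on $\cA\times B_1$ we can write $a\cdot b=\langle u_a,v_b\rangle$, with $u_a$ linear in $a$ and
\[\|u_a\|^2,\|v_b\|^2\le\Lambda:=\sqrt{2Kr}.\]
We claim that, for some $C'=C'(K)$,
\begin{equation}\label{eq:nu}
\nu(\theta)\le(1+C'r\theta)e^{20\Lambda\theta}\qquad\text{for }0\le\theta\le1/10.
\end{equation}

For $\theta\le1/(4\Lambda)$ we use a spectral argument of the kind familiar from the rigidity of Hadamard matrices \cite{KR}. Let $\Sigma=\E_aaa^T$ and $U(a)=\Sigma^{-1/2}a$, so $\E_a\|U(a)\|^2=r$. For $b\in B_\theta$,
\[\langle\E_a\chi(a,b)U(a),\Sigma^{1/2}b\rangle=\E_a\chi(a,b)(a\cdot b)\ge1-2\Lambda\theta,\qquad\|\Sigma^{1/2}b\|^2=\E_a(a\cdot b)^2\le1+\Lambda^2\theta.\]
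By Cauchy--Schwarz and \eqref{eq:parseval}, $\nu(\theta)\le(1+\Lambda^2\theta)(1-2\Lambda\theta)^{-2}\le1+C'r\theta$.

For $1/(4\Lambda)<\theta\le1/10$, put $\tau=10\theta$. As in Krivine's argument \cite{Kri}, expanding the sine in tensor powers of $u_a$ and $v_b$ gives $\sin(\tau\,a\cdot b)=\langle U(a),V(b)\rangle$, with $U$ odd and $\|U(a)\|^2,\|V(b)\|^2\le\sinh(\tau\Lambda)$. For $b\in B_\theta$,
\[\E_a\chi(a,b)\sin(\tau\,a\cdot b)\ge(1-\theta)\sin\tau-\theta\ge\theta.\]
So \eqref{eq:parseval} gives $\nu(\theta)\le e^{2\tau\Lambda}/(r\theta^2)\le32Ke^{20\Lambda\theta}$. This proves \eqref{eq:nu}.

By Lemma~\ref{lem:coarse} we also have $\nu(\theta)\le2^{\alpha r/10}$ for $\theta\le1-\gamma$, and trivially $\nu(\theta)\le2^r$. Therefore
\begin{align*}
Y\,\E[\deg(b)^p;b\in B_1]&=\int_0^1\nu(\theta)\,p(1-\theta)^{p-1}\,d\theta\\
&\le\int_0^\infty(1+C'r\theta)\,p\,e^{-(p-1-20\Lambda)\theta}\,d\theta+2^{\alpha r/10}0.9^p+2^r\gamma^p.
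\end{align*}
Since $p\ge\alpha r$ and $\Lambda=O(\sqrt r)$, the integral is $1+O(r/p)$ and the other two terms are $e^{-\Omega(p)}$.
\end{proof}

\section{Proof of Proposition~\ref{prop:poly}}

In this section $P$ denotes a quantity of size $\exp((\log n)^{O(1)})$, which may change from line to line. Let $D$ be a constant, large in terms of $\eps$, and put
\[\sigma=\lceil C\log n\rceil,\qquad\ell=\lceil\sigma\log(3n)\rceil+1,\qquad\Delta=\ell+D\sigma+1.\]
Thus $x\le2^\sigma$. We begin with two estimates for matrices with few rows.

\begin{lemma}\label{lem:few}
Let $0<y\le2^\sigma$.
\begin{enumerate}[(a)]
\item A random $m\times n$ matrix $R'$ satisfies $\P[X(R')\ge y]\le2^{m^3}y^{-n}$.
\item Let $V$ be spanned by $u\le(\log n)^{O(1)}$ random sign vectors, and let $z_1,\dots,z_\ell$ be further independent random sign vectors. The probability that $|(z_i+V)\cap\Omega_n|\ge y$ for all $i$ is at most $Py^{-n}$.
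\end{enumerate}
\end{lemma}
\begin{proof}
For (a), the set $\{a\in\Q^m:aR'\in\Omega_n\}$ has at least $2my$ elements, and it defines a closed set containing all columns of $R'$. By \eqref{eq:KW}, this closed set has density at most $1/y$. Take a union bound over closed sets.

For (b), we may assume $y>1$. Put $d=\lceil\log y\rceil\le\sigma$. Let $w_i$ be the largest Hamming distance from $z_i$ to a point of $(z_i+V)\cap\Omega_n$, and let $w=\min_iw_i$. For an index attaining the minimum, these points span an affine space of dimension at least $d$. Taking halved differences from $z_i$, we find $d$ independent vectors in $V\cap\{0,\pm1\}^n$ of weight at most $w$.

There are at most $(3n)^{wd}$ choices for these vectors. Given the choice, at least $d$ of the $u$ generators of $V$ lie in the span of these vectors and the earlier generators, a space of dimension at most $u$. This has probability at most $2^u2^{(u-n)d}$. In addition, each $z_i$ agrees with some vector of $V\cap\{0,\pm1\}^n$ of weight at least $w$ on the support of that vector. Given $V$, these events are independent and have probability at most $3^u2^{-w}$ each. The total is at most
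\[\sum_{w\ge1}(3n)^{wd}2^{u+(u-n)d}3^{u\ell}2^{-w\ell}\le P2^{-dn}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:poly}]
By Lemma~\ref{lem:few}(a) we may assume $r>11\sigma\Delta+\ell$. Suppose that $R$ has rank $r$, and let $\cF=\{f\in\Q^r:fR\in\Omega_n\}$. Call a list $f_1,\dots,f_t$ \emph{spread outside} $T\subseteq[r]$ if every nontrivial linear combination of it has at least $\Delta$ nonzero entries outside $T$. The list may be empty.

We will append the rows $f_1R,\dots,f_tR$ to $R$, and regard the result as an outcome of a random $(r+t)\times n$ matrix. This costs a factor $2^{tn}$. In this random model, fix $t\le\sigma$ and $T,J\subseteq[r]$ with $|J|\le\ell$, and condition on the rows in $T\cup J$ and the last $t$ rows. We claim that
\begin{equation}\label{eq:spread}
\P[\text{$R$ has rank $r$ and the last rows are $f_1R,\dots,f_tR$ for a list spread outside $T$}]\le2^{-3tn}.
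\end{equation}
For $t\ge1$, choose and reveal $r$ columns on which $R$ is invertible. This determines the $f_i$. Since $\Delta>\ell+Dt$, their matrix has $D$ disjoint invertible $t\times t$ submatrices outside $T\cup J$, found greedily. Applying Lemma~\ref{lem:halasz} to the other $n-r\ge\eps n$ columns bounds the probability by $2^nh^{\eps tn}$. This proves \eqref{eq:spread} for large $D$.

\smallskip\emph{Finding the structure.}
By \eqref{eq:spread}, the probability that $\cF$ contains a list of length $\sigma$ spread outside $\emptyset$ is at most $2^{-2\sigma n}\le x^{-n}$. Discard this event, and take a maximal such list $f_1,\dots,f_t$, with span $G$. Every $f\in\cF$ is then congruent modulo $G$ to a vector of weight less than $\Delta$.

We next absorb supports greedily; a similar step appears in \cite[Section 3]{HSW}. Start with $T=\emptyset$. While some $f\in\cF$ is not congruent modulo $G+\Q^T$ to $0$ or to some $\pm e_i$, write $f=g+\sum_ic_if_i$ with $g$ of weight less than $\Delta$, and add the support of $g$ to $T$. The restriction of $g$ to the newly added coordinates is neither $0$ nor $\pm e_i$. For any such vector $g'$ and any constant $z$, a uniform sign vector $b$ satisfies $g'\cdot b+z=\pm1$ with probability at most $3/4$. Indeed, if $g'$ has an entry outside $\{0,\pm1\}$, then at most one value of the corresponding sign works. Otherwise $g'$ has two entries $\pm1$, and at most three of the four corresponding sign patterns work.

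Suppose that the process runs for $10\sigma$ steps. Consider the submatrix formed by the rows in $T$ and the $t$ appended rows. Its columns all lie in the closed set defined by the vectors $(g,c)$. Revealing the $t$ appended coordinates first, and then those of $T$ in order, shows that this closed set has density at most $(3/4)^{10\sigma}$. A union bound over $t$, $T$ and closed sets bounds the probability by $P2^{\sigma n}(3/4)^{10\sigma n}\le Px^{-n}$. Discard this event too.

Finally, while the list is not spread outside $T$, take a nontrivial combination with fewer than $\Delta$ nonzero entries outside $T$. Add their positions to $T$, and delete from the list one vector occurring in the combination. The space $G+\Q^T$ can only grow. We end with $|T|\le11\sigma\Delta$ and a list $f_1,\dots,f_t\in\cF$, with $t<\sigma$, which is spread outside $T$. Every $f\in\cF$ is congruent modulo $\operatorname{span}(f_1,\dots,f_t)+\Q^T$ to $0$ or to some $\pm e_i$.

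\smallskip\emph{Using the structure.}
Let $z_1,\dots,z_r$ be the rows of $R$. Let $V$ be spanned by the $z_i$ with $i\in T$ together with $f_1R,\dots,f_tR$. Then
\[A(R)\subseteq V\cup\bigcup_{i\notin T}\pm(z_i+V).\]
Let $J$ consist of the $\ell$ indices $i\notin T$ for which $|(z_i+V)\cap\Omega_n|$ is largest, and let $\lambda$ be the least of these $\ell$ sizes. Let $R'$ consist of the rows in $T\cup J$ and the $t$ appended rows. Its rows are independent, because the list is spread outside $T$ and $\Delta>\ell$. Hence
\[2rX(R)\le2(|T|+t+\ell)X(R')+2(r-|T|-\ell)\lambda\le2(r+t)\max(X(R'),\lambda).\]
So $X(R)\ge x$ implies $\max(X(R'),\lambda)\ge2^{-t}x$.

For fixed $t,T,J$, this last event depends only on $R'$. In the random model it has probability at most $P2^{tn}x^{-n}$, by Lemma~\ref{lem:few}. Multiply by the conditional bound \eqref{eq:spread} and by the cost $2^{tn}$ of the appended rows. Summing over the at most $P$ choices of $t,T,J$ gives $Px^{-n}$, as required.
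\end{proof}

\end{document}
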